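\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ii}{{\rm i}}
\newcommand{\SLE}{{\rm SLE}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[20V model and a Cardy--Smirnov formula]{Twenty-Vertex model in a polygon\\ and a Cardy--Smirnov formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the uniform ice model on the triangular lattice (20-Vertex model) in a polygon with sides in three lattice directions and four marked boundary points. The external arrows alternate along the sides, and one of them is reversed. We prove that the refined enumeration according to the position of this arrow is conformally invariant in the scaling limit, and is given by the conformal map onto a rectangle. In particular, the ratio of the numbers of Schnyder woods of two triangulations differing by one flip tends to the conformal modulus, and the probabilities that Schnyder paths pass on a given side of a point tend to the coordinates of the conformal map. The proof combines an exact sum rule, obtained by reversing paths, with the scaling limit of the level lines of the height function.
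\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Counting ice configurations often leads to numbers that also count tilings. The best known instance is the correspondence between Alternating Sign Matrices and descending plane partitions. Di Francesco and Guitter \cite{DFG} discovered a counterpart for ice on the triangular lattice, the Twenty-Vertex (20V) model of Baxter \cite{Bax}: with suitable domain wall boundary conditions, its configurations are as numerous as certain domino tilings. Further identities of this kind and predictions for arctic curves followed \cite{DF,DDFG}. The same paper also considered a boundary condition, called DWBC4, in which the external arrows alternate along each side. It creates no domain wall, and no general formula was found for it.

For such boundaries, the natural question is whether the 20V model shares the \emph{conformal invariance} of domino tilings and spanning trees \cite{Ken,LSW}. A precise form of this question comes from the fact that 20V configurations are Schnyder woods \cite{Sch} of the triangular lattice. Li, Sun and Watson \cite{LiSW} conjectured that their paths are described by imaginary geometry \cite{MS} with $\kappa=1$, in analogy with a prediction of \cite{KMSW} for square ice.

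Much has been learned recently about height functions. The 20V height has logarithmic fluctuations \cite{DGPS}. The six-vertex height converges to the Gaussian free field for a range of weights \cite{DKLM,ADHLM}, which yields the conformal invariance of the four-state Potts model \cite{ADHLM2}. The preprint \cite{OAI} proves a free field limit, with zero boundary values and an implicit normalization, for a family of heights that includes that of the 20V model. None of these results concerns the Schnyder paths or the numbers of configurations.

Here we prove for these objects an analogue of the formula of Cardy and Smirnov \cite{Car,Smi}. Take a polygon whose boundary is cut into four arcs, and let $Z_k$ be the number of 20V configurations with one external arrow reversed on the $k$-th arc. If a conformal map onto the half-plane sends the ends of the arcs to $\alpha_0<\alpha_1<\alpha_2<\alpha_3$, we find that, as the mesh tends to $0$,
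\begin{equation}\label{eq:intro}
\frac{Z_0}{Z_1}\ \longrightarrow\
\frac{\int_{\alpha_0}^{\alpha_1}\prod_{k}|x-\alpha_k|^{-1/2}\,dx}{\int_{\alpha_1}^{\alpha_2}\prod_{k}|x-\alpha_k|^{-1/2}\,dx}\ .
\end{equation}
The right-hand side is the conformal modulus. It is also the limit of an electrical conductance, hence by Kirchhoff's theorem of a ratio of numbers of spanning trees. In this asymptotic sense, the link between the 20V model and free fermions survives in the absence of domain walls. We moreover recover the whole conformal map from the statistics of a Schnyder path. A rectangle plays the role that the equilateral triangle has in percolation.

There are two ingredients. The first is an exact linear relation between partition functions with different boundary arrows. The second is an asymptotic formula for the effect of reversing two more arrows. Inserting the second into the first gives enough relations to show that the refined enumeration is the boundary value of a holomorphic function. We do not prove that the paths converge to $\SLE_1$, so the conjecture of \cite{LiSW} remains open, and our polygons have sides in three directions only.

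The material is arranged as follows.

In Section \ref{sec:model}, we define the model, prove the sum rule (Theorem~\ref{thm:sum}) and state the main result (Theorem~\ref{thm:main}). Section \ref{sec:loop} maps the model onto the $O(2)$ loop model and lists the two results that we import. In Section \ref{sec:level}, we find the scaling limit of a level line and deduce that of ratios of partition functions (Proposition~\ref{prop:ratio}). The main theorem is proved in Section \ref{sec:proof}. Section \ref{sec:conclusion} discusses what remains to be done, and Appendix \ref{app} contains the crossing estimates.

\section{The 20V model with four marked points}\label{sec:model}

\subsection{Definition of the model: ice rule, legs and defect}

We use the equilateral triangular lattice of mesh $\delta$, with one family of lines horizontal. Faces pointing down are black and faces pointing up are white. A \emph{lattice polygon} $\Lambda$ is the closed region bounded by a simple cycle.

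To each boundary vertex $u$ we attach $\ell(u)\in\{0,1,2\}$ \emph{legs}, that is, external edges pointing away from $\Lambda$, with
\[
\sum_{u}(\ell(u)-1)=4\ .
\]
Each leg $e$ receives a label $k(e)\in\Z/4\Z$. From one leg to the next in counterclockwise order, the label increases by $1-m$, where $m$ is the number of boundary edges between them. These increments add up to $4$, so the rule is consistent.

A \emph{configuration with defect $e$} is an orientation of the edges of $\Lambda$ such that, legs included, the vertex carrying $e$ has four outgoing edges and every other vertex has three. We denote their number by $Z_e$, and set
\[
Z_k=\sum_{e:\,k(e)=k}Z_e\ ,\qquad k=0,1,2,3\ .
\]
We write $\PP_k$ for the uniform measure on the pairs (defect, configuration) counted by $Z_k$.

The \emph{standard} choice of legs is $\ell=2$ at four marked vertices $a_0,\dots,a_3$, in counterclockwise order, and $\ell=1$ elsewhere. The legs of label $k$ then run from $a_k$ to $a_{k+1}$. At an inner vertex, our condition is the ice rule. At an ordinary vertex of a side, two of the four edges of $\Lambda$ are outgoing. This is the ice rule with one incoming and one outgoing external arrow, as in DWBC4. In this language, both external arrows are outgoing at a marked vertex, and the defect turns one outgoing arrow into an incoming one.

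These numbers also count Schnyder woods, i.e.\ orientations of the inner edges of a triangulation with three outgoing edges at each inner vertex. Join the legs of label $k$ to a new vertex $v_k$, and add the cycle $v_0v_1v_2v_3$. If we add the diagonal $v_1v_3$ and take $v_1v_2v_3$ as outer face, then $v_0$ points to $v_1$, to $v_3$ and along exactly one leg. There are therefore $Z_0$ Schnyder woods. With the other diagonal, there are $Z_1$.

\subsection{Straight paths and the sum rule}

A directed path is \emph{straight} if, on arriving at a vertex with three outgoing edges, it leaves by the middle one. Straight paths are the monochromatic paths of a Schnyder wood. The next proof adapts the Euler count used in that theory \cite{Sch,LiSW}.

\begin{lemma}\label{lem:straight}
In a configuration with defect $e$, let $\Gamma$ be the straight path that starts along the outgoing edge opposite to $e$. Then $\Gamma$ is simple and ends on a leg of label $k(e)+2$.
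\end{lemma}

\begin{proof}
Let $x$ carry $e$, and join all legs to a vertex $\infty$. The faces of the resulting planar map are the triangles of $\Lambda$, and a face of degree $m+2$ between any two consecutive legs. Take a simple cycle $C$ and a side $R$ of it having neither $x$ nor $\infty$ as an inner vertex. Let $o(u)$ be the number of edges leaving $u\in C$ into $R$. If $R$ has $n$ inner vertices, it has $3n+\sum_u o(u)$ inner edges. By Euler's relation this number is also $3n+|C|-3+\sum_{F\subset R}(3-\deg F)$, where $F$ runs over faces. Hence
\begin{equation}\label{eq:euler}
\sum_{u\in C}(1-o(u))=3-\sum_{F\subset R}(3-\deg F)\ .
\end{equation}
A vertex where $C$ follows a straight path contributes $0$ to the left-hand side. Any other vertex contributes at most $1$.

Consider the four straight paths issued from $x$, one of which is $e$ itself. If one of them met itself or another one in $\Lambda$, we would get a cycle enclosing only triangles, for which the left-hand side of \eqref{eq:euler} is at most $2$. So the four paths are simple and disjoint, and end on legs. Apply \eqref{eq:euler} to the region between two consecutive ones. Both $x$ and $\infty$ contribute $1$, so that $\sum_F(3-\deg F)=1$. This sum is the total increment of the labels between the two terminal legs. The four labels are thus consecutive.
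\end{proof}

\begin{thm}\label{thm:sum}
For every lattice polygon and every choice of legs, reversing $\Gamma$ is a bijection between the configurations counted by $Z_k$ and by $Z_{k+2}$. In particular
\begin{equation}\label{eq:sum}
\sum_e \ii^{\,k(e)}\,Z_e=0\ .
\end{equation}
\end{thm}

\begin{proof}
Reverse the edges of $\Gamma$ that lie in $\Lambda$. This moves the defect from $e$ to the terminal leg $e'$. Every vertex of $\Gamma$ keeps exactly one outgoing edge on each side of it. The reversed path is therefore the straight path opposite to $e'$, and the operation is an involution.
\end{proof}

One may view \eqref{eq:sum} as a bijective counterpart of the conservation laws for quantum group currents \cite{IWWZ}.

\subsection{The Cardy--Smirnov formula}

Let $D$ be the interior of a simple polygon whose sides, run counterclockwise, point in the directions $1$, $e^{2\ii\pi/3}$ and $e^{4\ii\pi/3}$. Its corners are convex, of angle $\pi/3$, or reflex, of angle $5\pi/3$. The equilateral triangle is the simplest example, and every Jordan domain can be approximated by such polygons. Fix boundary points $a_0,\dots,a_3$, in counterclockwise order and distinct from the corners. There are a unique $\lambda>0$ and a unique conformal map
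\[
\Phi:D\to(0,\lambda)\times(0,1)
\]
sending $a_0,a_1,a_2,a_3$ to $0,\lambda,\lambda+\ii,\ii$. By the Schwarz--Christoffel formula, $\lambda$ is the right-hand side of \eqref{eq:intro}.

We take lattice polygons with the same sequence of side directions as $D$, whose corners and marked vertices converge to those of $D$. We then add the black face that fills the notch at each reflex corner. This defines $\Lambda=\Lambda_\delta$, which we equip with the standard legs. A point $z\in D$ stands for the nearest black face.

\begin{thm}\label{thm:main}
As $\delta\to0$, the following hold.
\begin{enumerate}
\item[(i)] The ratio $Z_0/Z_1$ tends to $\lambda$.
\item[(ii)] Under $\PP_k$, the starting point and the endpoint of $\Gamma$ each converge in law. The image under $\Phi$ of each limit is uniform on the corresponding side of the rectangle.
\item[(iii)] For every $z\in D$,
\[
\frac{Z_0}{Z_1}\,\PP_0(z\hbox{ is on the right of }\Gamma)+\ii\,\PP_1(z\hbox{ is on the right of }\Gamma)\ \longrightarrow\ \Phi(z)\ .
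\]
\end{enumerate}
\end{thm}

\section{Mapping to the $O(2)$ loop model}\label{sec:loop}

\subsection{Heights}

To a configuration we associate a height $h$, defined on the faces of $\Lambda$ and on the outer faces that share an edge with it. It is larger by $1$ on the left of each arrow than on its right, and even on black faces. When we pass a boundary vertex counterclockwise, the outer value changes by the number of incoming minus outgoing edges of $\Lambda$ at that vertex. The outer values are thus prescribed by the legs and the defect, up to a constant, and configurations correspond bijectively to their extensions.

We call the black faces \emph{sites}. Two sites are adjacent if they share a vertex, and sites form a triangular lattice whose lines we call \emph{rows}. The outer sites form a circuit $\cC$. We put $\varphi=h/2$ on sites, and denote by $\xi$ its restriction to $\cC$. When the defect is not at a corner, $\xi$ jumps by
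\begin{itemize}
\item $\ell(u)-1$ at a vertex $u$ of a side, with an extra $-1$ at the defect;
\item $-1$ at a convex corner and $+1$ at a reflex corner.
\end{itemize}
We write $Z(\xi)$ for the number of configurations.

The height of a white face is forced by its three neighbors, unless these agree, in which case there are two choices. Each pair of adjacent sites borders exactly one white face. Hence $\varphi$ is an integer function with increments in $\{0,\pm1\}$, and its weight is proportional to $2^{-N(\varphi)/2}$, where $N$ counts the adjacent pairs with different values. This equivalence is well known, see e.g.\ \cite{GL}.

Let $\PP^\xi$ be the law with this weight and boundary values $\xi$. We call $\xi=\xi_\delta$ \emph{regular} if it is bounded, and constant apart from a fixed number of jumps $\pm1$ whose positions converge to distinct points of $\partial D$. We regard $\varphi$ as constant on the hexagon around each site and write $\varphi(\psi)=\int\varphi\,\psi$.

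Height functions are stable under pointwise maximum and minimum. The four functions theorem \cite{AD} therefore gives, for boundary values $\xi\le\xi'$ that agree on a segment $b$,
\begin{equation}\label{eq:mono}
Z(\xi+\one_b)\,Z(\xi')\le Z(\xi'+\one_b)\,Z(\xi)\ ,\qquad \EE^\xi[\varphi(z)]\le\EE^{\xi'}[\varphi(z)]\ .
\end{equation}
This applies to arbitrary outer values of $h$, including those with a defect at a corner.

\subsection{Spins and loops}

The interfaces of the spins $\sigma=(-1)^\varphi$ are disjoint curves on a hexagonal lattice. Given $\sigma$, the increments of $\varphi$ amount to an orientation of each interface. With constant boundary values, $\sigma$ has weight $2^{\#{\rm loops}}\,2^{-N/2}$ and the loops are oriented independently and uniformly. This is the $O(2)$ loop model with edge weight $1/\sqrt2$. We use the following two results about it.

\begin{thm}[Duminil-Copin, Glazman, Peled, Spinka \cite{DGPS}]\label{thm:DGPS}
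The spin measures satisfy the FKG lattice condition, and are therefore increasing in any conditioning on spins. The measures with $+$ and with $-$ boundary conditions have the same infinite-volume limit $\mu$, which has the symmetries of the lattice and only finite loops. For all $\rho,\epsilon>0$ there is $c>0$ such that an $r\times\rho r$ lattice parallelogram is crossed lengthwise by a $+$ path with probability at least $c$, whatever the spins outside its $\epsilon r$-neighborhood.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{OAI}}]\label{thm:OAI}
There is a constant $c_0$ such that, in lattice approximations from inside of a disc with zero boundary values,
\[
\EE[\varphi(\psi)\varphi(\psi')]\to c_0\iint\psi(z)\,G(z,z')\,\psi'(z')\,dz\,dz'
\]
for all smooth compactly supported $\psi,\psi'$. Here $G$ is the Dirichlet Green function of the disc.
\end{thm}

From now on $\mu$ includes the independent orientations of the loops, and $\langle\cdot\rangle$ is its expectation. A \emph{pinning} is a conditioning on finitely many spins, the other sites being \emph{free}. We write $B(z,r)$ for a disc and $A(z;r,R)$ for an annulus, with $r\ge\delta$. The following consequences of Theorem~\ref{thm:DGPS} are of a standard type, and are proved in Appendix~\ref{app}.

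\begin{lemma}\label{lem:rsw}
There is $\alpha\in(0,1/2]$ such that the following hold, uniformly in $\delta$ and in the pinning, and also with the signs exchanged.
\begin{enumerate}
\item[(a)] If all pinned spins in $A(z;r,R)$ are $+$, a $+$ circuit goes around this annulus with probability at least $1-C(r/R)^\alpha$. More generally, let $\Omega$ be a component of the free sites in $A(z;r,R)$, or in $B(z,R)$, whose pinned neighbors in that region are $+$. Then a $-$ path in $\Omega$ crosses the annulus with probability at most $C(r/R)^\alpha$.
\item[(b)] If all pinned spins in $A(z;r,2r)$ are $+$, the number of interface arcs that cross it has exponential tails.
\item[(c)] Suppose that a second pinning is obtained from a first by adding $+$ spins in a connected set. The two measures can be coupled to agree outside the innermost $+$ circuit of the first configuration around that set. The same holds with inside and outside exchanged.
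\item[(d)] For spin patterns $s_i$ on finitely many fixed disjoint compact convex sets, $\mu(\bigcap_i s_i)/\prod_i\mu(s_i)$ is bounded above and away from $0$.
\item[(e)] If $\chi$ is smooth and supported in a disc at a fixed distance from the pinned spins, all moments of $\varphi(\Delta\chi)$ are bounded.
\end{enumerate}
\end{lemma}

Let $\xi$ be regular and let $\tau$ be the pinning $\sigma=(-1)^\xi$ on $\cC$. Let $\cE$ be the event that the interfaces cross $\cC$ with the orientations prescribed by $\xi$. Then
\begin{equation}\label{eq:cond}
\PP^\xi=\mu(\,\cdot\mid\tau,\cE)\ ,\qquad \mu(\cE\mid\tau)\ge c>0\ .
\end{equation}
The equality is the Markov property of the heights. For the bound, choose a non-crossing pairing of the upward jumps with the downward jumps. By Theorem~\ref{thm:DGPS}, with probability bounded below there are monochromatic paths, in fixed disjoint tubes, that force the interfaces to realize this pairing on both sides of $\cC$. Each of the resulting loops has one orientation compatible with $\xi$.

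\section{Scaling limit of the level lines}\label{sec:level}

\subsection{Harmonicity of the conditional height}

The mean height stays harmonic under any conditioning at a distance. The idea of transporting harmonicity by reflection positivity, through separated pinned regions, comes from \cite{ADHLM,OAI}. We give a short version suited to the spins $\sigma$.

\begin{prop}\label{prop:harm}
Let $\xi$ be regular and $\chi\in C_c^\infty(D)$. Let $X=X_\delta$ be bounded by $1$ and depend only on the heights outside a fixed neighborhood of the support of $\chi$. Then $\EE^\xi[X\,\varphi(\Delta\chi)]\to0$.
\end{prop}

\begin{proof}
Put $Y=\varphi(\Delta\chi)$. By a partition of unity, we may assume that $\chi$ is supported in a disc $B$ with $B\Subset T'\Subset T\Subset D$, where $T',T$ are open triangles with sides along rows, and that $X$ depends only on the heights outside $T$. By the Markov property, we may even take $X$ to be a function of the heights along $\partial T$. In view of \eqref{eq:cond}, we must show that $\langle X'Y\mid\tau\rangle\to0$, where $X'=X\one_\cE$.

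Let $H_1,H_2,H_3$ be the closed half-planes whose union is the complement of $T'$. Moving $T'$ slightly, we assume that their boundary lines avoid the corners of $D$ and the jumps. Let $H_i^\epsilon$ be the $\epsilon$-neighborhood of $H_i$. Inside a large disc containing $D$, consider the convex sets
\[
U_1=H_1\setminus(H_2^\epsilon\cup H_3^\epsilon)\ ,\qquad U_2=H_2\setminus H_3^\epsilon\ ,\qquad U_3=H_3\ .
\]
Their union $U$ covers the complement of $T'$ except for three corridors of width $\epsilon$. We call \emph{gates} the corners of $T'$ and the points where $\partial H_2$ or $\partial H_3$ meets $\partial D$. The sign of a gate is $+$ in the first case, and that of $\tau$ in the second.

\smallskip\noindent\emph{Step 1: plugging the gates.} Take $\epsilon\ll\eta\ll1$. Let $\Pi$ be the pinning made of $\tau$ and, for each gate $p$, of the sign of $p$ on
\[
\big(B(p,\eta)\cap U\big)\cup\big(B(p,4\epsilon)\setminus T'\big)\ .
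\]
Use Lemma~\ref{lem:rsw}(a,c) at each gate. Outside an event of probability $O(\eta^\alpha)$, the measures given $\tau$ and given $\Pi$ then differ only inside monochromatic circuits that stay away from $B$, from $\partial T$ and from the jumps. This affects neither $X'$ nor $Y$. By (e),
\[
\langle X'Y\mid\tau\rangle=\langle X'Y\mid\Pi\rangle+O(\eta^{\alpha/2})\ .
\]

\smallskip\noindent\emph{Step 2: reduction to finitely many signs.} Condition further on the spin pattern $s$ on $U$. All sites bordering $T'$ are now pinned. Follow outwards the interface arcs that start on $\partial T'$. Call an arc short if it comes back to $T'$ while staying in $T$ and in a single $U_i$, and long otherwise. Long arcs have diameter at least $c\eta$. By (b), their number $M$ is tight for fixed $\eta$, uniformly in $\epsilon$ and $\delta$.

Let $\omega$ be the list of orientations of the first edges of the long arcs. Given $s,\Pi,\omega$, the weight of an oriented configuration is a product of two factors. One involves $T'$ and the short arcs, the other involves the rest. So $X'$ and $Y$ are conditionally independent, and
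\[
|\langle X'Y\mid s,\Pi\rangle|\le\sum_\omega|\langle Y\one_\omega\mid s,\Pi\rangle|\ .
\]
The spins pinned by $\Pi$ but not by $s$ lie within $4\epsilon$ of the gates. Applying (a,c,e) in the annuli $A(p;4\epsilon,\eta/2)$, we get
\[
\langle Y\one_\omega\mid s,\Pi\rangle=\langle Y\one_\omega\mid s\rangle+O\big((\epsilon/\eta)^{\alpha/2}\big)\ .
\]
We choose first $\eta$, then a cutoff for $M$, then $\epsilon$. It remains to prove that $\langle Y\one_\omega\mid s\rangle\to0$ for fixed $\epsilon$, uniformly in $s$ and $\omega$.

Let $F_i$ be the indicator that the configuration in $U_i$ agrees with $s$ and $\omega$, divided by $\mu(\sigma=s\hbox{ on }U_i)$. By (d), it suffices to prove that
\begin{equation}\label{eq:null}
\langle Y F_1F_2F_3\rangle\to0\ ,
\end{equation}
uniformly in $s$ and $\omega$. All limits below are uniform in this sense.

\smallskip\noindent\emph{Step 3: reflection positivity.} Let $\theta_L$ be the reflection of the heights in a row $L$. In a symmetric domain, the two sides of $L$ are independent and equally distributed given the heights on $L$. In the limit, $\|W\|_L^2:=\langle W\,\theta_LW\rangle\ge0$ for any local function $W$ of the increments on one side of $L$. Therefore
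\begin{equation}\label{eq:CS}
|\langle WW'\rangle|\le\|W\|_L\,\|W'\|_L
\end{equation}
when $W$ and $W'$ are on opposite sides. Only products of reflected copies of $Y,F_1,F_2,F_3$ with disjoint supports will occur, and their expectations are bounded by (d,e).

Let $\vec n$ be one of the six directions normal to the rows. Say that $W$ is \emph{null in direction $\vec n$} if $\|W\|_L\to0$ for every row $L$ normal to $\vec n$ at a positive distance beyond its support. We make three observations.

First, it is enough to check this for rows that are far away. Indeed, if $L_t$ is the row at distance $t$, then \eqref{eq:CS} and translation invariance give
\[
\|W\|^2_{L_{(t+t')/2}}\le\|W\|_{L_t}\,\|W\|_{L_{t'}}\ ,
\]
and we may iterate with $t$ small.

Second, if $W$ is null in direction $\vec n$, it is null in all directions. Let $L$ be a row as in the definition, and $L'$ a distant row in a direction making an angle $\pi/3$ with $\vec n$. Then $\theta_{L'}W$ lies beyond $L$, so $\|W\|_{L'}^2\le\|W\|_L\|\theta_{L'}W\|_L\to0$. Repeating this covers the six directions.

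Third, if $W$ is null and a row $L$ separates it strictly from $F_i$, then $WF_i$ is null. For a distant row $L'$ parallel to $L$, we have indeed
\[
\|WF_i\|_{L'}^2\le\|W\|_L\ \|F_i\,\theta_{L'}(WF_i)\|_L\to0\ .
\]

Now $Y$ is null. If $L$ misses $B$, then $\theta_LY=\varphi(\Delta\chi')$ where $\chi,\chi'$ have disjoint supports. In a large disc, Theorem~\ref{thm:OAI} gives for its correlation with $Y$ the limit $c_0\int\nabla\chi\cdot\nabla\chi'=0$, and (a,c,e) transfer this to $\mu$. By the choice of the $U_i$, the third observation shows that $YF_1$ and then $YF_1F_2$ are null. A last use of \eqref{eq:CS} gives \eqref{eq:null}.
\end{proof}

\subsection{Convergence to $\SLE_4$}

A \emph{level line} $\gamma$ is the interface that enters $\Lambda$ at a jump of $\xi$. It should not be confused with the straight path $\Gamma$. Let $D_n$ be the domain slit by the first $n$ steps of $\gamma$. The heights on its boundary are piecewise constant, with a jump at the tip. Let $u_n$ be their harmonic extension, and $m_n(z)=\EE^\xi[\varphi(z)\mid\gamma[0,n]]$.

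\begin{lemma}\label{lem:mean}
Let $\xi$ be regular, and let $n=n_\delta\ge0$ be a stopping time before which $\gamma$ stays at a fixed distance from $z_0\in D$. Then $m_n(z_0)-u_n(z_0)\to0$ in $L^1$.
\end{lemma}

\begin{proof}
The loops inside $\cC$ are oriented independently. So $m_n(z)$ is the conditional mean of the height that $z$ would have if they were erased. That height is bounded, and changes only across level lines. By \eqref{eq:cond}, the conditional law has density at most $K=1/\mu(\cE\mid\tau,\gamma[0,n])$ with respect to a pinning of $\mu$, and $\EE^\xi[K]\le C$.

Let $d(z)$ be the distance from $z$ to $\partial D_n$. Lemma~\ref{lem:rsw}(a) gives
\begin{equation}\label{eq:holder}
|m_n(z)-m_n(z')|\le CK\big((|z-z'|+\delta)/d(z)\big)^\alpha\ .
\end{equation}
If the component of $z$ in $D_n\cap B(z,r)$ touches a single boundary arc of constant height, the same lemma and Beurling's estimate give
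\begin{equation}\label{eq:bdry}
|m_n(z)-u_n(z)|\le CK\big((d(z)+\delta)/r\big)^\alpha\ .
\end{equation}

Pass to a subsequence and to a coupling in which $K$ and the set $\gamma[0,n]$ converge, and in which $m_n-u_n$ converges locally uniformly off the limiting set. This is possible by \eqref{eq:holder}. Apply Proposition~\ref{prop:harm} with $X$ equal to the sign of $m_n(\Delta\chi)$ if $\gamma[0,n]$ avoids a neighborhood of the support of $\chi$, and to $0$ otherwise. It shows that the limit of $m_n-u_n$ is harmonic.

Run a Brownian motion from $z_0$ until it is at distance $d\ll r$ from $\partial D_n$. Map $D_n$ onto the unit disc, with $z_0\mapsto0$. By Beurling's estimate, the component considered in \eqref{eq:bdry} has an image of diameter $O(\sqrt r)$. If it touches two arcs, this image is within $O(\sqrt r)$ of a jump. So \eqref{eq:bdry} applies at the stopping point, except with probability $O(\sqrt r)$. The limit of $|m_n(z_0)-u_n(z_0)|$ is thus at most $CK(d/r)^\alpha+C\sqrt r$. Let $d\to0$ and then $r\to0$.
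\end{proof}

Fix a conformal map $f:D\to\HH$ whose pole is not a jump, and identify boundary points with their images. For $\xi$ with jumps $e_j=\pm1$ at the points $w_j$, define
\[
\cZ(\xi)=\prod_{i<j}|w_i-w_j|^{e_ie_j/2}\ .
\]
Suppose that $w_1=y$ and $w_2=y'$ are consecutive jumps of opposite signs inside the same side of $D$. For a Loewner chain $g_t$ started at $y$ with driving function $W_t$, put $w_1(t)=W_t$, $w_j(t)=g_t(w_j)$ for $j\ge2$, and
\[
M_t=|W_t-g_t(y')|^{1/2}\,\prod_{i<j}|w_i(t)-w_j(t)|^{e_ie_j/2}\,\prod_{j\ge3}g_t'(w_j)^{1/4}\ .
\]
When the curve reaches $y'$, the factors involving $y$ and $y'$ cancel. We denote the remaining value by $M_{\rm end}$.

\begin{prop}\label{prop:sle}
Let $V\subset\overline D$ be a closed set which a crosscut separates from the other jumps and from the pole of $f$. Assume that chordal $\SLE_4$ from $y$ to $y'$ almost surely either leaves $V$ or stays in its relative interior. Then the level line from $y$ satisfies
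\[
\PP^\xi(\gamma\hbox{ ends at }y'\hbox{ and }\gamma\subset V)\ \longrightarrow\ \EE_{\SLE_4}\big[\one_{\gamma\subset V}\,M_{\rm end}/M_0\big]\ .
\]
\end{prop}

\begin{proof}
We follow the martingale method of \cite{LSW,SS}. Stop $\gamma$ when it reaches the crosscut, or when $|W_t-g_t(y')|$ falls below a small constant. Up to a constant and an error $o(1)$, we have $u_n(z)=-\frac1\pi\sum_je_j\arg(g_t(z)-w_j(t))$. Cut time at the successive moments when $t$ has increased by $\epsilon^2$ or $W$ has moved by $\epsilon$. For $z$ beyond the crosscut, Loewner's equation gives, between two such moments,
\[
\pi e_1\,\Delta u(z)=\Im\left[\frac{\Delta W-\beta\,\Delta t}{g_t(z)-W_t}+\frac{(\Delta W)^2-4\,\Delta t}{2\,(g_t(z)-W_t)^2}\right]+O(\epsilon^3)\ ,\qquad
\beta=\sum_{j\ge2}\frac{2e_1e_j}{W_t-w_j(t)}\ ,
\]
where $\Delta$ denotes the increment. Since $m_n(z)$ is a martingale, Lemma~\ref{lem:mean} shows that the conditional mean of the left-hand side tends to $0$ in $L^1$. Taking two values of $z$, we find that $\Delta W-\beta\Delta t$ and $(\Delta W)^2-4\Delta t$ have conditional means $O(\epsilon^3)+o(1)$. Hence the stopped driving function converges in law to the solution of
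\[
dW_t=2\,dB_t+\beta\,dt\ ,
\]
with $B_t$ a standard Brownian motion.

By \cite{SW}, this process has density $M_t/M_0$ with respect to chordal $\SLE_4$ from $y$ to $y'$. The density is bounded until the crosscut is reached. The limiting curve is therefore simple, avoids $\partial D$, and ends at $y'$ unless it reaches the crosscut.

Convergence of the driving function implies that any Hausdorff limit of the stopped level line contains this curve, and is contained in its union with $\partial D$. By Lemma~\ref{lem:rsw}(a) and \eqref{eq:cond}, it almost surely misses any given boundary point other than the jumps. Being connected, it is equal to the curve.

Finally, stop $\gamma$ when it first enters $B(y',r)$. At most two components of $A(y';r,\sqrt r)\cap D_n$ cross this annulus, and each has a monochromatic boundary in it. By (a), the probability that $\gamma$ crosses the annulus again is $O(r^{\alpha/2})$. If it does not, it ends at $y'$.
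\end{proof}

\subsection{Ratios of partition functions}

The product $\cZ$ is the partition function of the free field with these boundary values \cite{Dub}. We now show that it gives the interaction between jumps in the 20V model. Put $\widehat Z=Z/\cZ$, and write $\sim$ for a ratio tending to $1$.

Call a segment $b=[y,y']$ of a side \emph{short} if it lies strictly inside the base of an equilateral triangle $V\subset\overline D$ that meets $\partial D$ only along this base.

\begin{prop}\label{prop:ratio}
For each short segment $b=[y,y']$, there are numbers $\Theta(y,y')=\Theta_\delta(y,y')$ such that
\[
\widehat Z(\xi\pm\one_b)\sim\Theta(y,y')\,\widehat Z(\xi)
\]
for both signs, and for every regular $\xi$ that is constant near $b$.
\end{prop}

\begin{proof}
It suffices to compare two choices of $(\xi,\pm)$. Shrinking $V$ and shifting heights, we may assume that $\xi=0$ on the base of $V$ for both. Let $V_\eta$ be the closed $\eta$-neighborhood of $b$ in $\overline D$.

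We first claim that, under $\mu(\cdot\mid\tau)$, a $+$ path in $V$ separates $V_\eta$ from the two other sides of $V$ with probability at least $1-q_\eta$, where $\lim_{\eta\to0}\limsup_{\delta\to0}q_\eta=0$. This probability can only decrease if we set to $-$ all spins outside $V$, except along a segment of the base slightly larger than $b$. There is then a single level line in $V$, and it provides the required path if it avoids $V_\eta$. Since $\SLE_4$ stays at a positive distance from $b$, the claim follows from Proposition~\ref{prop:sle} applied in the triangle $V$.

Let $E_\eta$ be the event that, for the boundary values $\xi^\pm=\xi\pm\one_b$, the level line from $y$ ends at $y'$ and stays in $V_\eta$. For such a line $\gamma$, let $S_\gamma$ be the set of sites that it borders or cuts off. Replacing the heights on $S_\gamma$ by $0$, we get
\[
Z(\xi^\pm)\,\PP^{\xi^\pm}(E_\eta)=Z(\xi)\sum_{\gamma\subset V_\eta}a(\gamma)\,\PP^\xi(\varphi=0\hbox{ on }S_\gamma)\ ,
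\]
where the weight $a(\gamma)$ depends neither on $\xi$ nor on the sign.

Let $p(\gamma)$ be the probability that $\sigma=+$ on $S_\gamma$ when all spins outside $V$ are $+$. By monotonicity, and by conditioning on the outermost separating $+$ path,
\[
(1-q_\eta)\,p(\gamma)\le\mu(\sigma=+\hbox{ on }S_\gamma\mid\tau)\le p(\gamma)\ .
\]
By Lemma~\ref{lem:rsw}(c), pinning $S_\gamma$ changes the probability of $\cE$ by at most $q_\eta$. With \eqref{eq:cond}, this gives
\begin{equation}\label{eq:r1}
Z(\xi^\pm)\,\PP^{\xi^\pm}(E_\eta)=(1+O(q_\eta))\ Z(\xi)\sum_{\gamma\subset V_\eta}a(\gamma)\,p(\gamma)\ .
\end{equation}

Proposition~\ref{prop:sle} applies to $\xi^\pm$ and $V_\eta$ for all but countably many $\eta$. Here $M_0=|y-y'|^{1/2}\cZ(\xi^\pm)$, and $M_{\rm end}\to\cZ(\xi)$ uniformly over $\gamma\subset V_\eta$ as $\eta\to0$. Hence
\begin{equation}\label{eq:r2}
\lim_{\delta\to0}\PP^{\xi^\pm}(E_\eta)=(1+o_\eta(1))\ \frac{\cZ(\xi)}{\cZ(\xi^\pm)}\ \frac{\PP_{\SLE_4}(\gamma\subset V_\eta)}{|y-y'|^{1/2}}\ .
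\end{equation}
The last probability is positive. Dividing \eqref{eq:r1} by \eqref{eq:r2}, we see that $\widehat Z(\xi^\pm)/\widehat Z(\xi)$ is independent of $\xi$ and of the sign, up to a factor that tends to $1$ when $\delta\to0$ and then $\eta\to0$.
\end{proof}

\section{Proof of the Cardy--Smirnov formula}\label{sec:proof}

Let $\xi_x$ be the boundary values for the standard legs and a defect at the vertex $x$. Let $\nu_k^\delta$ be the measure that gives mass $Z_e/(Z_0+Z_1+Z_2+Z_3)$ to the position of each leg $e$ of label $k$. Along a subsequence, $\nu_k^\delta$ converges to a measure $\nu_k$ on the closed arc from $a_k$ to $a_{k+1}$. The total mass is $1$. Put
\[
\nu=\sum_{k=0}^3\ii^{\,k}\,\nu_k\ .
\]
We choose the pole of $f$ between $a_3$ and $a_0$, away from the corners and from the atoms of $\nu_3$. Then $\nu$ is a complex measure on $\R$, and $\nu(\R)=0$ by \eqref{eq:sum}. Our task is to identify $\nu$.

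\subsection{Moving one leg}

Let $I\subset\R$ be an open interval in the $k$-th arc, containing no corner, and let $b=[y,y']\subset I$ be short. We modify the standard legs by moving the leg of $y$ to $y'$. This changes $\xi_x$ into $\xi_x-\one_b$, and lowers by $1$ the labels between $y$ and $y'$. Moving instead the leg of $y'$ to $y$ gives $\xi_x+\one_b$, and raises these labels by $1$. Introduce the boundary value from $\HH$
\[
J(x)=\Big(\frac{x-y}{x-y'}\Big)^{1/2}\ ,
\]
which is positive outside $b$ and equal to $-\ii|J(x)|$ inside $b$. Thus $J^{\pm1}$ has exactly the phase by which $\ii^{\,k(e)}$ is multiplied in the two modifications. The next lemma shows that its modulus is the factor by which $Z_e$ is multiplied.

\begin{lemma}\label{lem:mult}
There are numbers $c^\pm_\delta>0$ such that
\[
Z(\xi_x\mp\one_b)=c_\delta^\pm\,\big(|J(x)|^{\pm1}+o(1)\big)\,Z(\xi_x)\ ,
\]
uniformly over the boundary vertices $x$ outside any neighborhood of $\{y,y'\}$.
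\end{lemma}

\begin{proof}
The defect is a jump $-1$, so $\cZ(\xi_x\mp\one_b)/\cZ(\xi_x)$ is a constant times $|J(x)|^{\pm1}$. Suppose first that $x=x_\delta$ converges to a point other than $y$, $y'$, a corner, a marked point or the pole. We must show that
\begin{equation}\label{eq:want}
\widehat Z(\xi_x\mp\one_b)\sim\Theta(y,y')\,\widehat Z(\xi_x)\ .
\end{equation}
For $x$ outside $b$, this is Proposition~\ref{prop:ratio}.

Let $y<x<y'$. The function $\xi_x-\one_b$ has jumps $(-,-,+)$ at $(y,x,y')$. Removing the last two gives
\[
\widehat Z(\xi_x-\one_b)\sim\Theta(x,y')\,\widehat Z(\xi_y)\ .
\]
Choose $p$ with $y<p<x$. From jumps $(-,+,-)$ at $(y,p,x)$ we can remove a pair in two ways, whence
\[
\Theta(p,x)\,\widehat Z(\xi_y)\sim\Theta(y,p)\,\widehat Z(\xi_x)\ .
\]
Four alternating jumps at $y,p,x,y'$, added to boundary values that are constant near $b$, can also be removed in two ways, whence
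\[
\Theta(y,p)\,\Theta(x,y')\sim\Theta(p,x)\,\Theta(y,y')\ .
\]
The product of these three relations is \eqref{eq:want}. The case of $\xi_x+\one_b$ is the mirror image. Since $x_\delta$ is arbitrary, the convergence is uniform on compact sets of such points.

By \eqref{eq:mono}, the ratio $Z(\xi_x\mp\one_b)/Z(\xi_x)$ is monotone as $x$ runs along the complement of $b$, and its numerator vanishes if its denominator does. As $|J|$ is continuous there, the uniform convergence extends across the corners, the marked points and the pole.
\end{proof}

\subsection{Vanishing of the Cauchy transform}

\begin{lemma}\label{lem:cauchy}
The function $F(w)=\int d\nu(x)/(x-w)$ vanishes for $\Im w<0$.
\end{lemma}

\begin{proof}
Let $y,y'\in I$ be as above, and not atoms of $\nu$. Write the sum rule \eqref{eq:sum} for the modified legs, and divide it by $\ii^{\,k}c_\delta^\pm(Z_0+Z_1+Z_2+Z_3)$. The terms with $x$ within distance $r$ of $y$ or $y'$ have labels $k$ or $k\mp1$, so their sum lies in the quadrant $\R_+\mp\ii\,\R_+$. The sum of the other terms lies in the opposite quadrant. We let $\delta\to0$ using Lemma~\ref{lem:mult}, and then $r\to0$ by monotone convergence. Since $\nu(\R)=0$, we obtain
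\begin{equation}\label{eq:ineq}
\Re G_\pm\le0\ ,\qquad \pm\Im G_\pm\ge0\ ,\qquad\hbox{where}\quad G_\pm=\ii^{-k}\int\big(J(x)^{\pm1}-1\big)\,d\nu(x)\ .
\end{equation}

Take $y'=y+\epsilon$. For $x\in\HH$ we have
\[
J(x)^{\pm1}-1=\pm\frac{\epsilon}{\pi}\int_0^1\Big(\frac{t}{1-t}\Big)^{\pm1/2}\frac{dt}{x-y-\epsilon t}\ ,
\]
and $\int_0^1(t/(1-t))^{\pm1/2}dt=\pi/2$. Let $\rho\ge0$ be smooth with compact support in $I$. The function $\widehat\rho(x)=\int\rho(y)\,dy/(x-y+\ii0)$ is bounded and continuous. Therefore
\[
\frac2\epsilon\int\rho(y)\,G_\pm\,dy\ \underset{\epsilon\to0}{\longrightarrow}\ \pm\,\ii^{-k}\int\widehat\rho\,d\nu=\pm\,\ii^{-k}\int\rho(y)\,F(y-\ii0)\,dy\ .
\]
Using \eqref{eq:ineq} with both signs, we find that the distribution $\ii^{-k}F(y-\ii0)$ on $I$ has zero real part and non-negative imaginary part. By Schwarz reflection, $F$ extends holomorphically across $I$, with values in $\ii^{\,k+1}\R_+$.

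The argument of $F$ on $\R$ thus increases by $\pi/2$ at each $\alpha_k=f(a_k)$. So does that of $\prod_k(w-\alpha_k)^{1/2}$, defined in the lower half-plane. A constant multiple $Q$ of their quotient is therefore non-negative on $\R$, away from the corners and the marked points. By reflection, $Q$ is holomorphic in the plane minus these points.

Since $|F(w)|\le1/|\Im w|$, we have $|Q(w)|\le C|\Im w|^{-3/2}$ near each exceptional point $p$. Applying the maximum principle to $Q(w)\big((w-p)^2-r^2\big)^2\big((w-p)^2-9r^2\big)^2$ in $A(p;r,3r)$ gives $|Q(w)|\le C|w-p|^{-3/2}$. So $p$ is at most a simple pole, and a simple pole would make $Q$ change sign. Hence $Q$ is entire. At infinity, $|Q(w)|\le C|w|^{-2}|\Im w|^{-1}$ gives in the same way $Q\to0$. Hence $Q=0$.
\end{proof}

\subsection{Identification of the limit}

By Lemma~\ref{lem:cauchy} and the theorem of F.~and M.~Riesz \cite[Chapter II]{Gar}, $\nu$ has a density that is the boundary value of a function in the Hardy space $H^1(\HH)$. In particular, the $\nu_k$ have no atoms. The primitive $\Psi$ of this function is holomorphic in $\HH$ and continuous up to the boundary, including at infinity.

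Along the boundary, $\Psi$ runs once and monotonically around a rectangle whose side lengths are the masses of the $\nu_k$. This rectangle is non-degenerate, because $\Psi$ is not constant. By the argument principle, $\Psi$ is a conformal map onto it, and sends the marked points to its corners. Thus $\Psi\circ f$ is a positive multiple of $\Phi$, up to translation.

It follows that $\sum_k\nu_k$ is proportional to the pull-back of arc length by $\Phi$, whatever the subsequence. This proves (i), and (ii) for the starting point. By Theorem~\ref{thm:sum}, the endpoint under $\PP_k$ has the law of the starting point under $\PP_{k+2}$, which completes (ii).

For (iii), normalize the heights to have the same values on the arc from $a_3$ to $a_0$ under $\PP_0$ and $\PP_2$. Reversing $\Gamma$ then leaves $\varphi$ unchanged on its left, and raises it by $1$ on its right. Theorem~\ref{thm:sum} gives the exact identity
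\begin{equation}\label{eq:left}
\PP_0(z\hbox{ is on the right of }\Gamma)=\EE_2[\varphi(z)]-\EE_0[\varphi(z)]\ .
\end{equation}
By Lemma~\ref{lem:mean} with $n=0$, the mean $\EE^{\xi_x}[\varphi(z)]$ converges to the harmonic extension of $\xi_x$, uniformly for $x$ away from the corners and the marked points. Near these points it is bounded, by \eqref{eq:mono}, and the limiting law of $x$ has no atoms.

So \eqref{eq:left} converges to a bounded harmonic function. Its boundary values are $0$ from $a_3$ to $a_0$, and $1$ from $a_1$ to $a_2$. On the two other arcs, they are the distribution functions of the position of the defect. By (ii), these are the boundary values of $\Re\Phi/\lambda$. The same argument with $\PP_1$ and $\PP_3$ gives $\Im\Phi$. Theorem~\ref{thm:main} is proved. \qed

\section{Discussion/Conclusion}\label{sec:conclusion}

\subsection{Summary}

We have shown that a refined enumeration of 20V configurations, together with the statistics of one Schnyder path, computes the conformal map onto a rectangle. The proof turns on the agreement of two numbers. Moving a leg multiplies the terms of the sum rule by a phase $\pm\ii$, because a defect has four outgoing edges. It also multiplies them by a power $1/2$ of a distance, because level lines converge to $\SLE_4$. Phase and modulus combine into the holomorphic function $J$.

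\subsection{Towards $\SLE_1$}

The value $\kappa=1$ of \cite{LiSW} can be read heuristically from these facts. Along a straight path, a full turn changes $\varphi$ by $3$. By Proposition~\ref{prop:sle}, one unit of $\varphi$ behaves as the height gap of a level line, which is $\pi$ in the normalization of \cite{MS}. A full turn of a flow line changes the field by $2\pi(2/\sqrt\kappa-\sqrt\kappa/2)$. This equals $3\pi$ precisely for $\kappa=1$.

A proof that $\Gamma$ converges would require a version of Theorem~\ref{thm:main} in domains slit by a straight path. Theorem~\ref{thm:sum} needs no regularity of the boundary. Our boundary estimate \eqref{eq:bdry}, however, uses that the heights are piecewise constant, which fails along such a slit.

\subsection{Other boundary conditions}

For sides in the three remaining lattice directions, the standard legs fix the heights on white faces instead of black ones. We expect Theorem~\ref{thm:main} to hold when both kinds of sides are present, and indeed in any Jordan domain. It would also be interesting to treat $p>4$ marked points and $p-3$ defects. Proposition~\ref{prop:ratio} suggests that the numbers of Schnyder woods are then governed by the integrals of $\prod_{i<j}|x_i-x_j|^{1/2}\prod_{i,k}|x_i-\alpha_k|^{-1/2}$.

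\appendix
\section{A proof of Lemma~\ref{lem:rsw}}\label{app}

We use monotonicity throughout, and the fact that no loop crosses a monochromatic circuit. The two sides of such a circuit are therefore independent.

(a) By Theorem~\ref{thm:DGPS}, each dyadic annulus contains a $+$ circuit with probability at least $c$, whatever the spins outside it. Pinned $+$ spins only help. This proves the first claim.

For the second, set to $-$ all spins outside the region, which can only favor a $-$ crossing. The rest of the region acts on $\Omega$ only through the way in which it pairs the interfaces leaving $\Omega$. These leave at the ends of the $+$ arcs that border $\Omega$. In a disc, the two ends of each arc are necessarily paired together. In an annulus the same is true, except for the four ends of at most two arcs joining the two boundary circles. Setting the rest of the region to $+$ thus changes the law in $\Omega$ by a bounded factor, and the first claim applies.

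(b) A crossing of the annulus crosses, in the short direction, one of a bounded number of parallelograms lying well inside it. Consider one of them, with the crossings horizontal. Each interface crossing is bordered by a $+$ and a $-$ crossing. Reveal from the bottom, alternately, the lowest $-$ crossing and the lowest $+$ crossing above it.

Given such a $+$ crossing, set to $-$ the spins outside a vertically lengthened copy of the parallelogram. The spins below the crossing then have no influence on those above, and may be taken $+$. By Theorem~\ref{thm:DGPS}, with probability at least $c$ a $+$ path joins the crossing to the top, and forbids any further $-$ crossing. The number of rounds is thus dominated by a geometric variable.

(c) Sample the two configurations site by site in a monotone coupling. Start from the given set, and follow the $-$ clusters of the first configuration that touch it. The exploration stops on a circuit that is $+$ in the first configuration, hence in both. Beyond it the two conditional laws coincide, and we use the same spins and orientations.

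(d) By induction, it suffices to treat one convex set against the union of the others. Let $p(s,t)$ be the joint law of the two patterns, and
\[
R(s,t)=\frac{p(s,t)\,p(+,+)}{p(s,+)\,p(+,t)}\ .
\]
The FKG lattice condition passes to marginals and gives $1\le R(s,t)\le R(-,-)$. Whatever $s$ and $t$, a $+$ circuit separates the two sets with probability at least $c$. Conditioning on the outermost one, we get
\[
c\,\mu(s=-\mid t=-)\le\mu(s=-\mid t=+)\ ,\qquad c\,\mu(s=+\mid t=+)\le\mu(s=+\mid t=-)\ .
\]
Hence $R(-,-)\le c^{-2}$. So $p(s,t)$ is comparable to a product of a function of $s$ and a function of $t$, and therefore to the product of its marginals.

(e) Given the spins, $\varphi(\Delta\chi)$ is the sum over loops of $\pm\int_{\rm inside}\Delta\chi$, with independent signs. Only loops that meet the disc contribute. A loop of diameter about $2^{-j}$ adds $O(16^{-j})$ to the conditional variance, and crosses one of $O(4^j)$ annuli. Large loops are counted with annuli of a fixed small size. By (b), every $L^p$ norm of the conditional variance is at most $C_p\sum_j4^{-j}$. Khintchine's inequality concludes the proof. \qed

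\end{document}
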